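\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}} \newcommand{\ee}{\end{equation}}
\newcommand\R{{\mathbb R}} \newcommand\Z{{\mathbb Z}} \newcommand\N{{\mathbb N}}
\newcommand\E{{\mathbb E}} \newcommand\PP{{\mathbb P}} \newcommand\W{{\mathbb W}}
\renewcommand\P{{\mathcal P}} \newcommand\A{{\mathcal A}} \newcommand\Q{{\mathcal Q}}
\newcommand\cE{{\mathcal E}} \newcommand\cG{{\mathcal G}} \newcommand\cY{{\mathcal Y}}
\renewcommand\l{\lambda} \newcommand\eps{\varepsilon}
\DeclareMathOperator\tr{tr} \DeclareMathOperator\etr{etr} \DeclareMathOperator\Var{Var}
\newcommand\sca[1]{\langle #1\rangle}

\begin{document}

\title[Airy asymptotics for interacting matrix diffusions]{Airy asymptotics for interacting diffusions on positive definite matrices}
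\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study O'Connell's system of $N$ Brownian particles with one-sided interactions in the space of positive definite $n\times n$ matrices. When $N$ and time grow in proportion, we show that the logarithmic eigenvalues of the last particle converge to the top $n$ curves of the Airy line ensemble. The same holds for the inverse-Wishart polymer, whose free energy we thereby identify. The proof uses a planar duality which splits a matrix Whittaker measure into independent Whittaker measures of smaller dimension.
\end{abstract}

\maketitle

\section{Introduction}

One of the basic solvable models of random growth is the system
\be\label{sd}
dx_1=dB_1,\qquad dx_i=dB_i+e^{x_{i-1}-x_i}dt,\quad 2\le i\le N,
\ee
driven by independent Brownian motions. For a singular initial condition, $x_N(t)$ is the free energy of the polymer of O'Connell and Yor~\cite{oy}. Its law can be computed using the quantum Toda lattice~\cite{noc12}. As $N,t\to\infty$ it has Tracy--Widom fluctuations~\cite{bcf}, and it converges as a process to the Airy process~\cite{virag}.

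O'Connell~\cite{noc21} introduced a version of \eqref{sd} in which the particles are positive definite real symmetric $n\times n$ matrices. Its generator is
\be\label{T}
T=\Delta_{X_1}+\sum_{i=2}^N\,[\Delta_{X_i}+2\tr(X_{i-1}\partial_{X_i})],
\ee
where $\Delta$ is the invariant Laplacian. He proved that, for suitable initial laws, $X_N$ is one coordinate of a diffusion associated with the non-Abelian Toda lattice. For $n>1$ neither a Plancherel theory nor a formula in terms of paths is available, and he left open the law of $X_N(t)$ and its behaviour as $N,t\to\infty$ \cite[\S7.5]{noc21}. Arista, Bisi and O'Connell~\cite{abo} then studied a discrete-time analogue, the inverse-Wishart polymer, and expressed its law in terms of matrix Whittaker measures. Krajenbrink and Le Doussal~\cite{kl} found invariant measures and weak-noise Lax pairs for both models. Barraquand and Ouyang~\cite{bo} constructed stationary inverse-Wishart polymers, conjectured a law of large numbers for the logarithmic determinant, and proved an upper bound for it. To our knowledge, the first-order growth of the determinant has not been determined in either model.

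In this paper we solve the asymptotic problem. Let $X$ have generator $T/2$ and start from $(I,0,\ldots,0)$, and let $\Psi$ be the digamma function. Given $\kappa>0$, set
\be\label{scal}
\Psi'(u)=\kappa\quad(u>0),\qquad \sigma=\left(-N\Psi''(u)/2\right)^{1/3},\qquad t=\kappa N+2\sigma^2x .
\ee
We prove in Theorem~\ref{main} that, for every $n$ and $\kappa$, the eigenvalues $\l_1\ge\cdots\ge\l_n$ of $X_N(t)$ satisfy
$$\left(\frac{\ln\l_k-(u+\frac{n-1}4)t+N\Psi(u)}{\sigma}\right)_{1\le k\le n}\ \Longrightarrow\ (\A_k(x))_{1\le k\le n},$$
locally uniformly in $x$, where $\A$ is the parabolic Airy line ensemble. Thus all the eigenvalues grow at the same rate, and their fluctuations are of GUE type although the matrices are real. A version of this result holds with $n$ depending on $N$ in an arbitrary way (Theorem~\ref{anyn}). We also prove the corresponding statement for the inverse-Wishart polymer (Theorem~\ref{disc}).

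The largest eigenvalue is accessible from the scalar theory, because each diagonal entry of $X_N$ is itself a scalar polymer. The difficulty lies with the others. We treat them by means of an exact decomposition (Theorem~\ref{dec}), in which the $k$th line of a scalar Whittaker ensemble appears as the coefficient of a rank one matrix. This gives a recursive description of the law of the discrete model. We do not obtain a closed formula for the law of $X_N(t)$ at finite $N$.

The decomposition comes from the classical duality between Gaussian fields on a planar graph and on its dual. The way it is used here was suggested by the operation of root exchange for degenerate Whittaker models, see~\cite{ggs}. We also use the resampling method of Corwin and Hammond~\cite{ch14}, and the idea of Dimitrov and Matetski~\cite{dm} that a Gibbsian curve detects the curve below it.

The paper is arranged as follows. Section 2 defines the models and collects the scalar results we need. In Section 3 we represent the discrete model by a Gibbs measure on a rectangle, and in Section 4 we decompose this measure. Section 5 compares the eigenvalues with the scalar lines, and Section 6 contains the limit theorems. The appendices deal with the singular initial condition and with the scalar line ensembles.

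\section{Preliminaries}

Let $\P_n$ be the space of positive definite real symmetric $n\times n$ matrices. For $X\in\P_n$ we write $|X|=\det X$ and $\etr X=e^{\tr X}$, and $\l_1(X)\ge\cdots\ge\l_n(X)$ for the eigenvalues. The invariant measure on $\P_n$ is $\mu_n(dX)=|X|^{-(n+1)/2}\prod_{i\le j}dx_{ij}$. Throughout, $r=n-1$.

\subsection{Block coordinates}
Let $n\ge2$. Each $G\in\P_n$ can be written uniquely in each of the forms
\be\label{forms}
\text{(I)}\quad G=\begin{pmatrix}D&Dv^t\\ Dv&S+Dvv^t\end{pmatrix},\qquad
\text{(II)}\quad G=\begin{pmatrix}D+\eta^tS\eta&\eta^tS\\ S\eta&S\end{pmatrix},
\ee
with $D>0$, $S\in\P_r$ and $v,\eta\in\R^r$. In both cases $|G|=D|S|$. Denote the lower right $r\times r$ block of $G$ by $G_{**}$. In coordinates (I),
\be\label{cI}\begin{gathered}
\mu_n(dG)=(D^r/|S|)^{1/2}\mu_1(dD)\mu_r(dS)\,dv,\\
(G^{-1})_{11}=D^{-1}+v^tS^{-1}v,\qquad (G^{-1})_{**}=S^{-1},\\
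\tr(G'G^{-1})=D'/D+\tr(S'S^{-1})+D'(v-v')^tS^{-1}(v-v').
\end{gathered}\ee
In coordinates (II),
\be\label{cII}\begin{gathered}
\mu_n(dG)=(D^r/|S|)^{-1/2}\mu_1(dD)\mu_r(dS)\,d\eta,\\
(G^{-1})_{11}=D^{-1},\qquad (G^{-1})_{**}=S^{-1}+D^{-1}\eta\eta^t,\\
\tr(G'G^{-1})=D'/D+\tr(S'S^{-1})+D^{-1}(\eta-\eta')^tS'(\eta-\eta').
\end{gathered}\ee

\subsection{The diffusion and its discrete analogue}
Let $b_1,\ldots,b_N$ be independent $n\times n$ matrices of independent standard Brownian motions, and set $\beta_i=(b_i+b_i^t)/2$. The diffusion with generator $T/2$ solves the It\^o equations
\be\label{sde}
dX_i=X_i^{1/2}d\beta_i\,X_i^{1/2}+\left(\tfrac{n+1}4X_i+X_{i-1}\right)dt,\qquad 1\le i\le N,
\ee
where $X_0=0$. We always take $X(0)=(I,0,\ldots,0)$. For $n=1$ and $x_i=\ln X_i$ this is \eqref{sd}, with the initial condition of the O'Connell--Yor polymer.

For $a>r/2$, let $W(i,m)$, $i,m\ge1$, be independent, with $\mu_n$-density proportional to $|W|^{-a}\etr(-W^{-1})$. The inverse-Wishart polymer~\cite{abo} is defined by
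\be\label{iw}
Z(i,m)=A^{1/2}\,W(i,m)\,A^{1/2},\qquad A=Z(i-1,m)+Z(i,m-1),
\ee
with $Z(1,0)=I$ and all other boundary values zero. The following is proved in Appendix~\ref{appA}.

\begin{prop}\label{approx}
The system \eqref{sde} has a non-negative definite solution, unique in law. It lies in $\P_n^N$ for $t>0$, where
\be\label{logdet}
d\ln|X_i|=d\tr\beta_i+\tr(X_i^{-1}X_{i-1})\,dt .
\ee
As $a\to\infty$, the process $(a^mZ(i,m))_{i\le N}$, $m=\lfloor at\rfloor$, converges in law to $e^{(n+1)t/4}X(t)$, locally uniformly in $t$.
\end{prop}

\subsection{Scalar line ensembles}\label{sle}
Let $n=1$. For $k\le\min(N,m)$, let $Z_k(m)$ be the sum, over $k$-tuples of disjoint up/right lattice paths from $(1,1),\ldots,(k,1)$ to $(N-k+1,m),\ldots,(N,m)$, of the product of the weights $W$ visited. The log-gamma line ensemble is $Y_k(m)=Z_k(m)/Z_{k-1}(m)$, where $Z_0=1$.

In continuous time, let $z_k(t)$ be the integral of $e^{\text{energy}}$ over $k$-tuples of disjoint paths, the $i$th of which moves up from level $i$ at time $0$ to level $N-k+i$ at time $t$. The energy is the sum of the increments of the $B_j$ along the paths, and the integral is over the $k(N-k)$ jump times~\cite{noc12}. Set $y_k=z_k/z_{k-1}$. By the hook formula, the domain of integration has volume
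\be\label{vol}
t^{k(N-k)}\prod_{j=0}^{k-1}\frac{j!}{(N-1-j)!}.
\ee

If the weights have parameter $a-\gamma$, with $\gamma$ fixed and $a\to\infty$, then the partial sums of $\ln(aW)$ along each row converge to a Brownian motion with drift $\gamma+1/2$, and $a^{km}Z_k(m)$ is a Riemann sum. Hence, for fixed $N$,
\be\label{sconv}
\big(a^{m}Y_k(m)\big)_{k\le N}\Longrightarrow\big(e^{(\gamma+1/2)t}y_k(t)\big)_{k\le N},\qquad m=\lfloor at\rfloor,
\ee
locally uniformly in $t>0$.

Let $\A_1>\A_2>\cdots$ be the parabolic Airy line ensemble~\cite{ch14}. It is normalised so that $\A_k(x)+x^2$ is stationary, $\A_1(0)$ has the GUE Tracy--Widom law, and the curves are locally Brownian with variance $2$. Convergence of random curves will mean convergence in law for the locally uniform topology. Functions defined on a lattice are interpolated linearly after scaling.

\begin{prop}\label{scalar}
The following families, indexed by $k\ge1$, converge to $(\A_k(x))_{k\ge1}$ as $N\to\infty$.
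\begin{itemize}
\item[(i)] $L_k(x)=\sigma^{-1}(\ln y_k(t)-ut+N\Psi(u))$, with $u,\sigma,t$ as in \eqref{scal}.
\item[(ii)] $\sigma^{-1}(\ln Y_k(m)+(N+m)\Psi(\nu))$, where the weights have fixed parameter $2\nu>0$, $\sigma=(-N\Psi''(\nu))^{1/3}$ and $m=N+2\sigma^2x/\Psi'(\nu)$.
\end{itemize}
\end{prop}

Part (ii) is due to Aggarwal and Huang~\cite{ah}, building on~\cite{bcd,dw}. For $k=1$, part (i) is due to Vir\'ag~\cite{virag}. We have not found a reference for the lower curves in (i), and give a proof in Appendix~\ref{appB}.

\section{Whittaker measures on a rectangle}

For $p,q\in\Z^2$ write $p\to q$ if $q-p$ is one of the unit vectors $e_1,e_2$, and let $\delta=(1,1)$. Fix $M\ge N$ and set
$$R_k=\{1,\ldots,N-k\}\times\{1,\ldots,M-k\},\qquad R=R_0,\qquad d_k=(N-k,M-k).$$
For $X\in\P_n^R$ define
$$\Phi^n_a(X)=\prod_{j=0}^{N-1}|X_{d_j}|^{-a}\ \etr\Big(-X_\delta^{-1}-\sum_{p\to q\text{ in }R}X_pX_q^{-1}\Big).$$
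Let $\W^n_a$ be the probability measure with density proportional to $\Phi^n_a$ with respect to $\mu_n^{\otimes R}$. It is invariant under simultaneous conjugation of the $X_p$ by an orthogonal matrix. Its marginal on the diagonal $\{d_j\}$ is a matrix Whittaker measure. The next statement is essentially contained in~\cite{abo}; we give a direct proof in the form we need.

\begin{prop}\label{rim}
For $a>r/2$ the function $\Phi^n_a$ is integrable and, under $\W^n_a$, the sequence $(X_{(N,m)})_{m\le M}$ has the law of $(Z(N,m))_{m\le M}$.
\end{prop}

\begin{proof}
Let $\cY\subset\N^2$ be a Young diagram. Its rim $\{q\in\cY:q+\delta\notin\cY\}$ contains one point of each diagonal $p+\Z\delta$ which meets $\cY$. If $q$ is the rim point on the diagonal of $p$, put $\chi(p)=a(1-1_\cY(q+e_1)-1_\cY(q+e_2))$. Define
$$\Phi_\cY(X)=\prod_{p\in\cY}|X_p|^{-\chi(p)}\etr\Big(-X_\delta^{-1}-\sum_{p\to q\text{ in }\cY}X_pX_q^{-1}\Big),$$
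so that $\Phi_R=\Phi^n_a$. We show, by adding one box at a time, that the marginal of $\Phi_\cY$ on the rim is a constant multiple of the law of $Z$ on the rim.

Let $\cY'=\cY\cup\{q\}$, and let $p_1,\ldots,p_l=q$ be the diagonal of $q$ in $\cY'$. In passing from $\cY$ to $\cY'$, the function $\chi$ changes from $-a$ to $a$ on this diagonal and decreases by $a$ on the two adjacent diagonals. Let $A_j=\sum_{p\to p_j}X_p$, the sum being over $p\in\cY$, with $A_1=I$ if $p_1=\delta$. For $j<l$ let $B_j=X_{p_j+e_1}^{-1}+X_{p_j+e_2}^{-1}$. Integrating out $X_{p_j}$ produces the factor $K_{a}(A_j,B_j)$ in $\Phi_\cY$ and the factor $K_{-a}(A_j,B_j)$ in $\Phi_{\cY'}$, where
$$K_a(A,B)=\int|X|^a\etr(-AX^{-1}-BX)\,\mu_n(dX)=|A|^a|B|^{-a}K_{-a}(A,B).$$
The last equality follows from the substitution $X\mapsto CX^{-1}C$, where $C\in\P_n$ solves $CBC=A$. Since $|B_j|=|A_{j+1}|/(|X_{p_j+e_1}||X_{p_j+e_2}|)$, we have
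$$\prod_{j<l}|A_j|^a|B_j|^{-a}=|A_l|^{-a}\prod_p|X_p|^a,$$
where $p$ runs over the two adjacent diagonals. Therefore, after integrating out $X_{p_1},\ldots,X_{p_{l-1}}$, the ratio of $\Phi_{\cY'}$ to $\Phi_\cY$ is $|A_l|^a|X_q|^{-a}\etr(-A_lX_q^{-1})$. Up to a constant, this is the density of $A_l^{1/2}W(q)A_l^{1/2}$. The new rim is obtained from the old by adding $q$ and, if $l>1$, removing $p_{l-1}$. This completes the induction.
\end{proof}

When $n=1$ the whole array has a path interpretation. By the geometric RSK correspondence \cite{cosz}, \cite[\S3]{osz}, if $Y$ has law $\W^1_a$ then
\be\label{lines}
Y_k(m):=Y_{(N-k+1,\,m-k+1)},\qquad k\le\min(N,m),\quad m\le M,
\ee
is distributed as the log-gamma line ensemble of Section~\ref{sle}. We use the notation \eqref{lines} from now on.

\section{Duality and decomposition}

Let $n\ge2$. In coordinates (I), the measure $\W^n_a$ describes a scalar array $D$ and a $\P_r$-valued array $S$, coupled through a Gaussian field $v$. We will show that passing to the dual Gaussian field slides $S$ by one diagonal step relative to $D$. After $N$ steps the two arrays no longer overlap.

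For $D\in\P_1^R$, $S\in\P_r^R$ and $v,\eta:R_k\to\R^r$, define
\begin{align*}
\Q_k(v)&=v_\delta^tS_{(k+1)\delta}^{-1}v_\delta+\sum_{p\to q\text{ in }R_k}D_p\,(v_p-v_q)^tS_{q+k\delta}^{-1}(v_p-v_q),\\
\Q_k^*(\eta)&=\sum_{p\to q}D_q^{-1}(\eta_p-\eta_q)^tS_{p+k\delta}(\eta_p-\eta_q).
\end{align*}
In the second line $k\ge1$, we set $\eta=0$ off $R_k$, and the sum is over all edges of $\Z^2$ with an endpoint in $R_k$. Since $R_N$ is empty, we put $\Q_N=\Q_N^*=0$. Let
$$F_k=\Phi^1_a(D)\,\Phi^r_a(S)\prod_{j<k}D_{d_j}^{r/2},\qquad J_k=\prod_{p\in R_k}\left(D_p^r/|S_{p+k\delta}|\right)^{1/2}.$$
We consider the measures
$$\Pi_k\propto F_k\,J_k\,e^{-\Q_k(v)}\quad(0\le k\le N),\qquad \Pi_k^*\propto F_k\,J_k^{-1}e^{-\Q_k^*(\eta)}\quad(1\le k\le N).$$
The densities are with respect to $\mu_1$, $\mu_r$ and Lebesgue measure. By \eqref{cI}, $\Pi_0$ is $\W^n_a$ written in coordinates (I). At the other end,
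\be\label{end}
\Pi_N=\W^1_{a-r/2}\otimes\W^r_a .
\ee
The next two lemmas show in particular that all these measures can be normalised.

\begin{lem}\label{dual}
For $0\le k<N$, the pair $(D,S)$ has the same law under $\Pi_k$ and $\Pi^*_{k+1}$.
\end{lem}

\begin{proof}
Let $E$ be the edge set of $R_k$. For $e=(p\to q)\in E$ put $\rho_e=S_{q+k\delta}/D_p$, and let $\rho=\bigoplus_e\rho_e$ act on $(\R^r)^E$. Let $U\subset(\R^r)^E$ be the space of gradients $(v_p-v_q)$, so that $U^\perp$ is the space of divergence-free flows.

Label each bounded face of $R_k$ by its lower left corner, which is a point of $R_{k+1}$. The faces on the two sides of $e$ are then $p$ and $q-\delta$, where a label not in $R_{k+1}$ stands for the outer face. Thus $U^\perp$ is parametrised by functions $\eta:R_{k+1}\to\R^r$, the flow through $e$ being $\pm(\eta_p-\eta_{q-\delta})$. Since $q-\delta\to p$, the quadratic form of $\rho$ on $U^\perp$ is exactly $\Q^*_{k+1}(\eta)$.

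By Jacobi's identity for complementary minors, the restrictions of the quadratic forms satisfy $\det(\rho^{-1}|_U)=\det(\rho|_{U^\perp})/\det\rho$. Integrating over $v_\delta$ and over the gradient separately, we obtain
$$\int e^{-\Q_k}dv=\text{const}\cdot|S_{(k+1)\delta}|^{1/2}\prod_{p\to q\text{ in }R_k}\left(|S_{q+k\delta}|/D_p^r\right)^{1/2}\int e^{-\Q^*_{k+1}}d\eta .$$

Now multiply by $J_k$ and collect powers. A vertex $p\in R_k$ has two outgoing edges if $p\in R_{k+1}$, none if $p=d_k$, and one otherwise. So the power of $D_p$ is $-r/2$, $r/2$ or $0$ respectively. Count the factor $|S_{(k+1)\delta}|^{1/2}$ as an edge into $\delta$. Then $q\in R_k$ has two incoming edges if $q\in R_{k+1}+\delta$, and one otherwise. So the power of $|S_{q+k\delta}|$ is $1/2$ or $0$ respectively. The total factor is $D_{d_k}^{r/2}J_{k+1}^{-1}$, as required.
\end{proof}

For each $p\in R_k$, form a matrix $G_p$ from $(D_p,S_{p+k\delta},\eta_p)$ by (II), and replace this triple by the coordinates (I) of $G_p$. Leave all other entries of $D$ and $S$ unchanged. Call this bijection $\Theta_k$.

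\begin{lem}\label{change}
For $1\le k\le N$, the map $\Theta_k$ sends $\Pi_k^*$ to $\Pi_k$.
\end{lem}

\begin{proof}
We express both measures in terms of the $G_p$ and the unchanged entries. By \eqref{cI} and \eqref{cII}, the factors $J_k^{\pm1}$ turn the reference measure of the changed variables into $\prod_p\mu_n(dG_p)$. The powers of these variables in $F_k$ combine to $\prod_{j=k}^{N-1}|G_{d_j}|^{-a}$. Again by \eqref{cI} and \eqref{cII}, the terms in the exponent which involve the changed variables sum, in both cases, to minus
$$(G_\delta^{-1})_{11}+\sum_{\substack{p\to q\\ p,q\in R_k}}\tr(G_pG_q^{-1})
+\sum_{\substack{p\to q\\ p\in R_k,\ q\notin R_k}}\frac{(G_p)_{11}}{D_q}
+\sum_{\substack{p\to q\\ p\notin R_k,\ q\in R_k}}\tr\big(S_{p+k\delta}(G_q^{-1})_{**}\big).$$
The remaining factors are identical.
\end{proof}

We now construct a coupling. Start with $X$ of law $\W^n_a$, and let $(D^0,S^0,v^0)$ be its coordinates (I). Given stages $0,\ldots,k$, sample $\eta^{k+1}$ from its $\Pi_{k+1}^*$-conditional law given $(D^k,S^k)$, and set
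$$(D^{k+1},S^{k+1},v^{k+1})=\Theta_{k+1}(D^k,S^k,\eta^{k+1}).$$
By the two lemmas, stage $k$ has law $\Pi_k$. Put $Y=D^N$ and $\tilde X=S^N$. Comparing the two forms in \eqref{forms} we see that, for $p\in R_k$ and $k\ge1$,
\be\label{step}
D_p^k\ge D_p^{k-1},\qquad S^{k-1}_{p+k\delta}=S^k_{p+k\delta}+D^k_p\,v_p^k(v_p^k)^t,
\ee
while the other entries do not change at this step. In particular,
\be\label{mono}
D^k_p\le Y_p\ \text{ and }\ S^k_p\ge\tilde X_p\ \text{ for all }p,\qquad D^k_p=Y_p\ \text{ for }p\notin R_{k+1},
\ee
where matrices are ordered as quadratic forms. Define column vectors
$$w_1(m)=(1,v^0_{(N,m)}),\qquad w_{k+1}(m)=(0,v^k_{(N-k,m-k)}),\quad k\ge1.$$
Since $(N-k,m-k)\notin R_{k+1}$, iterating \eqref{step} gives
\be\label{partial}
X_{(N,m)}=\sum_{j=1}^kY_j(m)\,w_j(m)w_j(m)^t+0\oplus S^{k-1}_{(N,m)},\qquad 1\le k\le\min(N,m).
\ee
We have proved the following.

\begin{thm}\label{dec}
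Let $n\ge2$ and $a>r/2$. In the above coupling $X$ has law $\W^n_a$, the arrays $Y$ and $\tilde X$ are independent with laws $\W^1_{a-r/2}$ and $\W^r_a$, and
$$X_{(N,m)}=\sum_{k=1}^{\min(N,m)}Y_k(m)\,w_k(m)w_k(m)^t+0\oplus\tilde X_{(N,m)},\qquad m\le M.$$
Moreover, for $k<N$, the pair $(D^k,S^k)$ is determined by stage $k+1$, and given all the stages after $k$ the field $v^k$ is Gaussian with density proportional to $e^{-\Q_k}$.
\end{thm}

\section{Comparison with the scalar ensemble}

We work in the coupling of Theorem~\ref{dec}, with $N\ge n\ge2$, and write $\l_k(m)=\l_k(X_{(N,m)})$.

\subsection{Lower bound}
For $h:R\to\R$ and $1\le k\le r$, let
$$\cE_k(h)=h_\delta^2\tr\tilde X_{(k+1)\delta}^{-1}+\sum_{p\to q\text{ in }R_k}(h_p-h_q)^2\,Y_p\tr\tilde X_{q+k\delta}^{-1}.$$

\begin{prop}\label{low}
Let $n\le m\le M$, and suppose that $h=1$ at the sites $(N-k,m-k)$, $1\le k\le r$. Then, for $\eps,K>0$,
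$$\PP\Big(|X_{(N,m)}|<\eps^{2r}Y_1(m)\cdots Y_n(m),\ \max_k\cE_k(h)\le K\Big)\le2r\eps\sqrt K .$$
\end{prop}

\begin{proof}
Write $v_k=v^k_{(N-k,m-k)}$. By \eqref{partial} with $k=n$,
$$|X_{(N,m)}|\ge Y_1(m)\cdots Y_n(m)\det(v_1,\ldots,v_r)^2.$$
The absolute value of this determinant is the product over $k$ of the distances from $v_k$ to the span of $v_{k+1},\ldots,v_r$.

Condition on the stages after $k$, and choose a unit vector $\omega$ orthogonal to this span. Then $\omega\cdot v_k$ is centred Gaussian. For a Gaussian vector with density proportional to $e^{-\Q}$, the Cauchy--Schwarz inequality shows that a linear functional $\ell$ has variance at least $\ell(\phi)^2/2\Q(\phi)$, for any test vector $\phi\neq0$. Take $\phi=h\omega$. By \eqref{mono}, $\Q_k(h\omega)\le\cE_k(h)$. Hence $|\omega\cdot v_k|<\eps$ has conditional probability at most $2\eps\sqrt{\cE_k(h)}$. Since $\cE_k(h)$ is determined by the last stage, the claim follows on summing over $k$.
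\end{proof}

The quantities $\cE_k(h)$ can be estimated using scalar arrays alone. Let $\hat Y$ have law $\W^1_a$ and be independent of $Y$. Define $\hat\cE_k(h)$ by replacing each $\tr\tilde X_q^{-1}$ in $\cE_k(h)$ with $1/\hat Y_q$.

\begin{lem}\label{hat}
For every $K$, $\PP(\cE_k(h)>rK)\le r\,\PP(\hat\cE_k(h)>K)$.
\end{lem}

\begin{proof}
By \eqref{cI} and \eqref{mono}, $(X_q^{-1})_{**}=(S_q^0)^{-1}\le\tilde X_q^{-1}$ for all $q$. Apply this successively in dimensions $r,\ldots,2$. We obtain a coupling of $\tilde X$ and $\hat Y$, independent of $Y$, in which $(\tilde X_q^{-1})_{rr}\le1/\hat Y_q$ for all $q$. By orthogonal invariance there is such a coupling for each of the $r$ diagonal entries. Now use a union bound.
\end{proof}

\subsection{Upper bound}
Let $N\to\infty$, with $n$ fixed and $\sigma$ a constant multiple of $N^{1/3}$. The parameters $a,M,m_0$ and $u,\nu>0$ may depend on $N$, subject to $u+\nu=a-r/2$ and $\inf_N\nu>0$. For a positive function $F$ of the integer $m$, set
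\be\label{bracket}
\sca F(x)=\sigma^{-1}\big(\ln F(m)+m\Psi(\nu)+N\Psi(u)\big),\qquad m=m_0+2\sigma^2x/\Psi'(\nu).
\ee
We assume that each bounded range of $x$ corresponds, for large $N$, to values $n<m<M$. For random functions, write $f\lesssim g$ if $\sup_{|x|\le H}(f-g)^+\to0$ in probability for every $H$.

\begin{prop}\label{up}
If $(\sca{Y_k})_{k\le n}$ converges to $(\A_k)_{k\le n}$, then $\sca{\l_k}\lesssim\sca{Y_k}$ for $1\le k\le n$.
\end{prop}

\begin{proof}
Let $\tau_0(m)=\tr X_{(N,m)}$ and $\tau_k(m)=\tr S^{k-1}_{(N,m)}$ for $k\ge1$. By \eqref{partial}, $\tau_k\le\tau_{k-1}$. Also $\l_{k+1}\le\tau_k$, since the sum in \eqref{partial} has rank at most $k$. So it is enough to prove, by induction on $k$, that
\be\label{ind}
\sca{\tau_k}\lesssim\sca{Y_{k+1}},\qquad 0\le k\le r.
\ee

For $k=0$, let $\xi_j(m)$ be the $j$th diagonal entry of $X_{(N,m)}$. Then $\xi_1=Y_1$ and, by orthogonal invariance, each $\xi_j$ has the law of $Y_1$. So the functions $\sca{\xi_j}$ are tight. For each $m$ we have $\xi_j/\xi_1\le\l_1/\xi_1\le\omega_1^{-2}$, where $\omega$ is a top eigenvector, which we may take uniformly distributed on the sphere. Thus $(\sca{\xi_j}-\sca{\xi_1})^+\to0$ in probability at each $x$, and by tightness locally uniformly. This proves \eqref{ind} for $k=0$.

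Now let $k\ge1$. The induction hypothesis gives $\sca{\tau_k}\lesssim\sca{Y_k}$. We show that $Y_k$ can be resampled to come close to $Y_{k+1}$ without altering $\tau_k$.

Fix $H$, and let $m_\pm$ be the integers nearest to the times $x=\pm(H+1)$. By \eqref{mono}, the lines $Y_1,\ldots,Y_{k+1}$ are among the variables of stage $k$. Let $\cG$ be generated by all the variables of stage $k$ other than $Y_k(m)$, $m_-<m<m_+$. The line $Y_k$ occupies row $N-k+1$, which does not meet $R_k$. It therefore does not appear in $\Q_k$ or $J_k$, and by \eqref{step} the function $\tau_k$ is $\cG$-measurable.

From the density of $\Pi_k$ we read off the conditional law of $\ln Y_k$ on $[m_-,m_+]$ given $\cG$. It is a random walk bridge, with step density proportional to $\exp(-\nu s-e^{-s})$, reweighted by
\be\label{wt}
\mathcal W=\exp\Big(-\sum_{m_-<m<m_+}\Big[\frac{Y_{k+1}(m+1)}{Y_k(m)}+\frac{Y_k(m)}{Y_{k-1}(m-1)}\Big]\Big)\le1,
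\ee
where $Y_0=\infty$. The law of the bridge does not depend on $\nu$, so we may use the value in \eqref{bracket}.

The steps have mean $-\Psi(\nu)$ and variance $\Psi'(\nu)$. After the scaling \eqref{bracket}, the free walk thus converges to Brownian motion with variance $2$. The steps are log-concave, so the densities of the partial sums converge uniformly. It follows, on treating the two halves of the interval in turn, that bridges with convergent endpoints converge to Brownian bridges. The sum in \eqref{wt} has $O(\sigma^2/\Psi'(\nu))$ terms. Each ratio is $e^{-\Psi(\nu)}$ times the exponential of $\sigma$ times a difference of scaled curves, and $e^{-\Psi(\nu)}/\Psi'(\nu)$ is bounded. Hence $\mathcal W\to1$ along bridges which keep a fixed positive scaled distance from both neighbouring curves.

For $\eps>0$, let $\pi_N$ be the minimum, over lattice times $x\in[-H,H]$, of
$$\PP\big(\sca{Y_k}(x)<\sca{Y_{k+1}}(x)+\eps\ \big|\ \cG\big).$$
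This is a function of the neighbouring curves and the two endpoints. By Skorokhod representation we may suppose that these data converge almost surely, and in the limit they are strictly ordered. Given $x_N\to x$, choose a continuous path with the limiting endpoints, strictly between $\A_{k+1}$ and $\A_{k-1}$ (with $\A_0=\infty$), and within $\eps/2$ of $\A_{k+1}$ at $x$. A Brownian bridge stays in any given tube about this path with positive probability. The normalising constant of the reweighted law is at most one. Therefore $\liminf\pi_N>0$ almost surely in this representation, and so $1/\pi_N$ is tight.

Since $\tau_k$ and $Y_{k+1}$ are $\cG$-measurable, we have, with maxima over lattice times in $[-H,H]$,
$$\E\big[\pi_N;\ \max(\sca{\tau_k}-\sca{Y_{k+1}})>2\eps\big]\le\PP\big(\max(\sca{\tau_k}-\sca{Y_k})>\eps\big)\to0 .$$
As $1/\pi_N$ is tight, \eqref{ind} follows.
\end{proof}

\section{Limit theorems}

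\subsection{The diffusion}
Let $X$ be the solution of \eqref{sde}. With $u,\sigma,t$ as in \eqref{scal}, define
$$\Lambda^N_k(x)=\sigma^{-1}\Big(\ln\l_k(X_N(t))-\big(u+\tfrac{n-1}4\big)t+N\Psi(u)\Big).$$

\begin{thm}\label{main}
For every $n\ge1$ and $\kappa>0$, as $N\to\infty$, the process $(\Lambda_1^N,\ldots,\Lambda_n^N)$ converges in law to $(\A_1,\ldots,\A_n)$, uniformly on compact sets. In particular, in probability,
$$\frac1N\ln|X_N(\kappa N)|\to n\Big(\kappa\big(u+\tfrac{n-1}4\big)-\Psi(u)\Big).$$
\end{thm}

\begin{proof}
For $n=1$ this is Proposition~\ref{scalar}(i), so let $n\ge2$. In \eqref{bracket} take $u,\sigma$ as in \eqref{scal}, and
$$\nu=a-r/2-u,\qquad m_0=a\kappa N,\qquad M=\lceil2m_0\rceil.$$

First fix a large $N$ and let $a\to\infty$. Then
$$\Psi(\nu)=\ln a-(u+n/2)/a+O(a^{-2}),\qquad a\Psi'(\nu)\to1.$$
By Propositions~\ref{approx} and~\ref{rim}, $(\sca{\l_k})_{k\le n}$ converges in law to $(\Lambda_k^N)_{k\le n}$, uniformly on $|x|\le N^{1/10}$. By \eqref{sconv}, $(\sca{Y_k})_{k\le n}$ converges in the same sense to the curves $(L_k)_{k\le n}$ of Proposition~\ref{scalar}(i).

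Next we estimate the energies. Let $s=N^{-5}$, $j_0=\lceil as\rceil$ and $h_{(i,j)}=\min\{1,(j/j_0-1)^+\}$. Then
$$\hat\cE_k(h)=j_0^{-2}\sum_{j=j_0}^{2j_0-1}\ \sum_{i=1}^{N-k}\frac{Y_{(i,j)}}{\hat Y_{(i+k,\,j+k+1)}}.$$
In the notation \eqref{lines}, the summand is $Y_l(m)/\hat Y_{l-k}(m+1)$, where $l=N-i+1$ and $m=j+l-1$. So by \eqref{sconv}, as $a\to\infty$,
\be\label{elim}
\hat\cE_k(h)\Longrightarrow s^{-2}\int_s^{2s}e^{rt/2}\sum_{l=k+1}^N\frac{y_l(t)}{\hat y_{l-k}(t)}\,dt,
\ee
where $\hat y$ is an independent copy of $y$.

With probability tending to one as $N\to\infty$, the $2N$ Brownian motions defining $y$ and $\hat y$ are all bounded by $N^{-2}$ on $[0,2s]$. The energy of any family of paths is then at most $2$ in absolute value. By \eqref{vol}, $y_l(t)$ and $\hat y_l(t)$ are then within a factor $e^4$ of $t^{N+1-2l}(l-1)!/(N-l)!$, so that $y_l(t)/\hat y_{l-k}(t)\le e^8(N/t)^{2k}$. The right side of \eqref{elim} is therefore bounded by a fixed power of $N$, with probability tending to one.

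Now choose $a=a_N\to\infty$ so fast that each of the above approximations holds to within $1/N$ in the Prokhorov metric. It suffices to prove that $(\sca{\l_k})$ converges to $(\A_k)$ along this sequence. By Proposition~\ref{scalar}(i), $(\sca{Y_k})$ does so, and Proposition~\ref{up} gives
\be\label{u1}
\sca{\l_k}\lesssim\sca{Y_k},\qquad 1\le k\le n.
\ee

By Lemma~\ref{hat} there is a constant $C$ such that $\PP(\max_k\cE_k(h)>N^C)\to0$. Fix $H$, and choose a grid of $O(N)$ lattice times covering $[-H,H]$ with gaps at most $2/N$. Apply Proposition~\ref{low} at each of them, with $K=N^C$ and $\eps=N^{-C-2}$. With probability tending to one,
$$\sum_k\sca{\l_k}\ge\sum_k\sca{Y_k}-O(\sigma^{-1}\ln N)$$
at all the grid points.

By \eqref{logdet}, $\sum_k\Lambda_k^N$ is the sum of a Brownian motion with variance $2n$, a non-decreasing process, and a linear function with slope $O(\sigma)$. Its largest decrease over a subinterval of $[-H-1,H+1]$ of length at most $2/N$ therefore tends to zero in probability. The same holds for $\sum_k\sca{\l_k}$, by the choice of $a_N$. Since the $\sca{Y_k}$ are tight, we conclude that
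\be\label{l1}
\sum_k\sca{Y_k}\lesssim\sum_k\sca{\l_k}.
\ee
Together, \eqref{u1} and \eqref{l1} show that $\sca{\l_k}-\sca{Y_k}\to0$ locally uniformly, in probability, for each $k$.
\end{proof}

\subsection{Growing dimension}
For finite-dimensional distributions there is no need to keep $n$ fixed.

\begin{thm}\label{anyn}
Fix $K\ge1$ and $\kappa>0$, and let $n=n(N)\ge K$ be any sequence. Then the finite-dimensional distributions of $(\Lambda_k^N-\sigma^{-1}\ln n)_{k\le K}$ converge to those of $(\A_k)_{k\le K}$.
\end{thm}

\begin{proof}
By Theorem~\ref{main} and a subsequence argument, we may assume that $n\to\infty$. For $G\in\P_n$, let $G^{(k)}$ be its upper left $k\times k$ corner and put $t_k(G)=\sum_{j\ge k}\l_j(G)$. We claim that, if the law of $G$ is orthogonally invariant, then
\be\label{corner}
\ln\big(|G^{(k)}|/|G^{(k-1)}|\big)-\ln\big(t_k(G)/n\big)
\ee
is tight for each $k$, uniformly over $n\ge k$ and over such laws.

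Indeed, write $G=O\,\mathrm{diag}(\l)\,O^t$, with $O$ Haar distributed and independent of $\l$. Let $e_k(\l)$ be the elementary symmetric polynomial. By the Cauchy--Binet formula, $\binom nk|G^{(k)}|/e_k(\l)$ is a convex combination of the variables $\zeta_J=\binom nk\det(O_{\{1,\ldots,k\},J})^2$, $|J|=k$, with coefficients independent of $O$. The $\zeta_J$ have a common law with mean one, and $1/\zeta_J$ is tight in $n$, by the Gaussian limit of the entries of $\sqrt n\,O$. By Markov's inequality, the combination exceeds $1/\eps$ with probability at most $\eps$, and is less than $\eps$ with probability at most $2\PP(\zeta_J<2\eps)$. Finally, $e_k\le t_1\cdots t_k\le k!\,e_k$. This proves the claim.

Let $d=K+1$. The drifts and covariances in \eqref{sde} show that $(e^{-(n-d)t/4}X_i^{(d)}(t))_{i\le N}$ solves the martingale problem in dimension $d$, so Theorem~\ref{main} applies to it. By uniqueness, the law of $X_N(t)$ is orthogonally invariant. Apply \eqref{corner} to both $X_N(t)$ and $X_N^{(d)}(t)$. We find that
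$$\ln\big(t_k(X_N(t))/n\big)-\ln\l_k(X_N^{(d)}(t))$$
is tight for $k\le d$. So the stated convergence holds with $t_k$ in place of $\l_k$, for all $k\le d$. As the limit is strictly ordered, $t_{k+1}/t_k\to0$ in probability for $k\le K$. Hence $\l_k/t_k=1-t_{k+1}/t_k\to1$.
\end{proof}

\subsection{The inverse-Wishart polymer}
The same argument applies with $a$ fixed.

\begin{thm}\label{disc}
Fix $n\ge1$ and $a>(n-1)/2$. Set
$$\nu=\frac a2-\frac{n-1}4,\qquad\sigma=(-N\Psi''(\nu))^{1/3},\qquad m=N+2\sigma^2x/\Psi'(\nu).$$
Then $\big(\sigma^{-1}[\ln\l_k(Z(N,m))+(N+m)\Psi(\nu)]\big)_{k\le n}$ converges in law to $(\A_k(x))_{k\le n}$, uniformly on compact sets. In particular, in probability,
$$\frac1N\ln|Z(N,N)|\to-2n\,\Psi\Big(\frac a2-\frac{n-1}4\Big).$$
\end{thm}

\begin{proof}
We may assume that $n\ge2$. Take $u=\nu$, $m_0=N$ and $M=2N$ in \eqref{bracket}. Propositions~\ref{scalar}(ii) and~\ref{up} give \eqref{u1}.

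For the lower bound take $h\equiv1$, so that $\hat\cE_k(h)=1/\hat Y_{(k+1)\delta}$. Put $\hat Y_0=1$, and regard $0\to\delta$ as an edge. For $2\le l\le 2n$, let $\Gamma_l$ be the sum of $\hat Y_p/\hat Y_q$ over the edges $p\to q$ with $q_1+q_2=l$. Rescale, in the integral of $\Phi^1_a$, all the variables $\hat Y_q$ with $q_1+q_2\ge l$ by a common factor. This gives $\E e^{-(\theta-1)\Gamma_l}=\theta^{-aj}$ for all $\theta>0$, where $j\le N$ is the number of points $d_i$ among them. So $\Gamma_l$ has a gamma law with mean at most $aN$.

Multiplying ratios along a path from $0$ to $(k+1)\delta$, we get $\hat\cE_k(h)\le N^{4k+2}$ with probability tending to one. A bounded range of $x$ contains only $O(N^{2/3})$ lattice times. Hence Lemma~\ref{hat} and Proposition~\ref{low} give \eqref{l1}, and the result follows as before.
\end{proof}

This determines the limiting free energy considered in~\cite{bo}, where $n$ and $a$ are denoted by $d$ and $2\theta$.

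\appendix

\section{The singular initial condition}\label{appA}

Here we prove Proposition~\ref{approx}. Consider any non-negative definite solution of \eqref{sde}. The diffusion coefficient of $X_i$ has norm at most $C\|X_i\|$. So Gronwall's lemma and induction on $i$ give $\E\|X_i(t)\|^2\le Ct^{2i-2}$ for $t\le1$. The supremum on $[0,t]$ of the martingale part of $X_i$ then has second moment at most $Ct^{2i-1}$. By the Borel--Cantelli lemma along $t=2^{-j}$, it is almost surely $O(t^{i-3/4})$ as $t\to0$. Inserting this in \eqref{sde}, we obtain inductively
$$X_i(t)=\frac{t^{i-1}}{(i-1)!}\,(I+o(1)),\qquad t\to0 .$$

Thus, up to a positive stopping time, every $X_i$ lies in the convex cone $\{\l_1\le2\l_n\}$, and is non-singular for $t>0$. On this cone the map $X\mapsto X^{1/2}\otimes X^{1/2}$ is homogeneous of degree one and smooth away from $0$, hence Lipschitz. So two solutions with the same driving noise agree up to a positive time. It\^o's formula gives \eqref{logdet}, which shows that $|X_i|$ cannot vanish later. The coefficients are locally Lipschitz on $\P_n^N$ and have linear growth. Pathwise uniqueness, and hence uniqueness in law, follows.

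Let $c=ae^{-(n+1)/(4a)}$ and $\Xi_i(m)=c^mZ(i,m)$. By \eqref{iw},
$$\Xi_i(m)=A^{1/2}\,cW(i,m)\,A^{1/2},\qquad A=\Xi_i(m-1)+c^{-1}\Xi_{i-1}(m).$$
The standard formulas for inverse Wishart moments give, for symmetric $B$,
$$\E\,cW=\Big(1+\frac{n+1}{4a}+O(a^{-2})\Big)I,\qquad \Var\tr(B\,cW)=\frac{\tr B^2}a+O(a^{-2}),$$
and $\E\|cW-I\|^4=O(a^{-2})$. The conditional means and covariances of the increments of $\Xi$, multiplied by $a$, therefore converge locally uniformly to the coefficients of \eqref{sde}, and they satisfy linear growth bounds. By the usual diffusion approximation \cite[\S11.2]{sv}, the processes $\Xi(\lfloor at\rfloor)$ are tight, and each limit point is a weak solution of \eqref{sde}. This proves existence and, by uniqueness, convergence.

\section{Convergence of the scalar line ensembles}\label{appB}

Here we prove Proposition~\ref{scalar}. For part (i) we use the following results.
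\begin{itemize}
\item[(a)] Given the other curves and the values outside an interval, $L_1,\ldots,L_k$ on that interval are independent Brownian bridges of variance $2$, reweighted by $\exp(-\sum_{j\le k}\int V_j\,dx)$. Here $V_j=2\sigma^2e^{\sigma(L_{j+1}-L_j)}$. See \cite{noc12} and \cite[Proposition 3.4]{ch16}.
\item[(b)] $L_1(0)$ converges to the GUE Tracy--Widom law~\cite{bcf}.
\item[(c)] The variables $N^{-1/3}\big(\ln y_1(t)-\inf_{s>0}(st-N\Psi(s))\big)$ are tight as $N\to\infty$, uniformly for $t/N$ in a compact subset of $(0,\infty)$~\cite{ls}. By Taylor expansion, the limit points of $L_1(x)+x^2$, $x\in\R$, therefore form a tight family.
\item[(d)] Suppose that an infinite non-intersecting line ensemble has the Brownian Gibbs property with variance $2$, and that its top curve plus $x^2$ is tight uniformly in $x\in\R$. Then it has the law of $\A$ plus an independent random affine function~\cite{ah}.
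\end{itemize}

We also use some standard facts about log-concave laws~\cite{sw}. They are preserved by linear maps and weak limits. On the line, such a law is either a point mass or has a density bounded by the reciprocal of its standard deviation. Its central moments are bounded by constant multiples of the corresponding powers of the standard deviation. In particular, a tight family of such laws has bounded moments. The use of log-concavity to control the increments of line ensembles is due to Wu~\cite{wu}.

\begin{lem}\label{lc}
The finite-dimensional distributions of $(L_k(x))_{k,x}$ are log-concave, and $\Var(L_k(x)-L_k(x'))\le2|x-x'|$.
\end{lem}

\begin{proof}
Under $\W^1_a$ the density of $\ln Y$ is log-concave, so the first claim follows from \eqref{sconv}. For the second, fix $0<s<t$ and $\eps\in(0,1)$. Condition on the event that $Y_k(m-1)/Y_k(m)\ge(1-\eps)a$ for $as<m\le at$. This event is convex in $\ln Y$, and by \eqref{sconv} its probability tends to one as $a\to\infty$. On it, the Hessian of minus the logarithmic density dominates $(1-\eps)a$ times the sum of the squared increments of $\ln Y_k$ over these times. By the Brascamp--Lieb inequality~\cite{bl}, the total increment has conditional variance at most $(t-s+1/a)/(1-\eps)$. Letting $a\to\infty$ and then $\eps\to0$ gives $\Var(\ln y_k(t)-\ln y_k(s))\le t-s$.
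\end{proof}

By Kolmogorov's criterion, the centred processes $L_k(x)-L_k(0)-\E[L_k(x)-L_k(0)]$ are tight. Put $\Sigma_k=L_1+\cdots+L_k$ and $f_k=\E\Sigma_k$. Let $h\ge0$ be a symmetric tent function, and let $L-\eps h$ be the ensemble in which the top $k$ curves are lowered by $\eps h$. By (a) and the Cameron--Martin formula, for bounded $F$,
\be\label{cm}
\E F(L-\eps h)=\E\Big[F(L)\exp\Big(-\frac\eps2\int h'd\Sigma_k-\frac{k\eps^2}4\int(h')^2+\int(1-e^{-\sigma\eps h})V_k\Big)\Big].
\ee
Take $F=1$, apply Jensen's inequality, divide by $\eps$ and let $\eps\downarrow0$. By Fatou's lemma,
\be\label{ward}
\frac12\int h'df_k\ \ge\ \sigma\,\E\int hV_k\ \ge\ \sigma\,\E\int h\,(L_{k+1}-L_k)^+
\ee
for $\sigma\ge1$. The left side is a positive multiple of $2f_k(x)-f_k(x-w)-f_k(x+w)$, where $[x-w,x+w]$ is the support of $h$. In particular, $f_k$ is concave.

\subsection{Tightness}
We show by induction on $k$ that $(L_1,\ldots,L_k)$ is tight and that its limit points are weakly ordered. For $k=1$, (c) and log-concavity show that $f_1(x)$ is bounded in $N$ for each $x$. Being concave, $f_1$ is then locally Lipschitz uniformly in $N$, and tightness follows.

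For the induction step, it is enough to work along a subsequence on which $(L_1,\ldots,L_k)$ converges. Then $f_k$ converges locally uniformly to a concave function $f$. By the ordering and (c), $f(x)\le C-kx^2$. By \eqref{ward},
\be\label{ord}
\E\int_J(L_{k+1}-L_k)^+\,dx\to0
\ee
for every compact interval $J$.

Fix $J=[-H,H]$. Since $f$ is not affine on any half-line, there are compact intervals $I_-$ and $I_+$, to the left and right of $J$, on which it is not affine. We claim that, for some constants $C,c>0$ and all large $N$,
\be\label{nl}
\PP\big(\sup\nolimits_{I_\pm}L_{k+1}\ge-C\big)\ge c .
\ee
Otherwise, on one of the two intervals, the supremum tends to $-\infty$ in probability along a further subsequence. Condition on $L_{k+1}$, on the endpoint values, and on the differences of the top $k$ curves. By (a), $\Sigma_k$ is then a Brownian bridge on this interval, reweighted by $\exp(-\int V_k)$. The conditioned values of the top $k$ curves are tight, so the weight tends to one in probability under the bridge. Hence $f$ is affine on the interval, a contradiction.

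Let $\zeta=L_{k+1}(0)-\E L_{k+1}(0)$ and $g=f_{k+1}+\zeta$. Then $g$ is a random concave function, and $L_{k+1}-g$ is tight. So \eqref{nl} holds for $g$, with other constants. The two events in question are both of the form $\{\zeta\ge\text{const}\}$, so they occur together with probability at least $c$. When they do, $g\ge-C$ on $J$ by concavity. Also, $\int_Jg^+$ is tight by \eqref{ord}. A non-negative concave function on $J$ is at most twice its average. Therefore, for some $C'$,
$$\PP\big(\sup\nolimits_J|g|\le C'\big)\ge c/2 .$$

Since $g(0)$ is log-concave, this bounds its variance, which is $\Var\zeta$. Thus $\zeta$ is tight, and it follows that $f_{k+1}$ is bounded on $J$. As $H$ is arbitrary and $f_{k+1}$ is concave, $f_{k+1}$ is locally Lipschitz uniformly in $N$. So $L_{k+1}$ is tight, and \eqref{ord} gives the ordering.

\subsection{Identification of the limit}
Let $\mathcal L$ be a limit point. For fixed $x$, the gap $\mathcal L_k(x)-\mathcal L_{k+1}(x)$ is non-negative and log-concave. Apply \eqref{cm} with $\eps=1$, $h(x)=1$, and $F$ the indicator of $\{L_k(x)-L_{k+1}(x)>-1/2\}$. Dropping the last term in the exponent, we see that $\PP(L_k(x)-L_{k+1}(x)>1/2)$ is bounded away from zero. So the gap is not identically zero, and by log-concavity it is almost surely positive.

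We can now pass to the limit in (a), using a Skorokhod representation. The limiting endpoints are strictly ordered. Brownian bridges almost surely either avoid or strictly cross one another and the curve $\mathcal L_{k+1}$, and they avoid with positive probability (see \cite[\S2]{ch14}). The weight in (a) thus converges almost surely to the indicator of avoidance. Hence $\mathcal L$ is non-intersecting and has the Brownian Gibbs property.

By (c) and (d), $\mathcal L$ has the law of $\A+\mathfrak lx+\mathfrak c$, with $(\mathfrak l,\mathfrak c)$ independent of $\A$. By (c), $\mathfrak l=0$. By (b), $\A_1(0)+\mathfrak c$ has the law of $\A_1(0)$, and comparing characteristic functions near the origin gives $\mathfrak c=0$. This proves (i).

For (ii), Barraquand, Corwin and Dimitrov~\cite{bcd} prove that the top curve plus $x^2$ converges, at each $x$, to the Tracy--Widom law. Dimitrov and Wu~\cite{dw} prove that, for the log-gamma Gibbs property, such one-point control implies tightness of the whole ensemble and the Brownian Gibbs property of its limit points. The limit is then identified by (d), as above. This is the argument of~\cite{ah}, where it is written for even $N$.

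\begin{thebibliography}{99}

\bibitem{ah} Aggarwal, A., Huang, J.: Strong characterization for the Airy line ensemble. Invent. Math. (2025). arXiv:2308.11908

\bibitem{abo} Arista, J., Bisi, E., O'Connell, N.: Matrix Whittaker processes. Probab. Theory Relat. Fields {\bf 187}, 203--257 (2023)

\bibitem{bcd} Barraquand, G., Corwin, I., Dimitrov, E.: Fluctuations of the log-gamma polymer free energy with general parameters and slopes. Probab. Theory Relat. Fields {\bf 181}, 113--195 (2021)

\bibitem{bo} Barraquand, G., Ouyang, Z.: Stationary inverse-Wishart polymers. arXiv:2511.14375

\bibitem{bcf} Borodin, A., Corwin, I., Ferrari, P.: Free energy fluctuations for directed polymers in random media in $1+1$ dimension. Comm. Pure Appl. Math. {\bf 67}, 1129--1214 (2014)

\bibitem{bl} Brascamp, H.J., Lieb, E.H.: On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. J. Funct. Anal. {\bf 22}, 366--389 (1976)

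\bibitem{ch14} Corwin, I., Hammond, A.: Brownian Gibbs property for Airy line ensembles. Invent. Math. {\bf 195}, 441--508 (2014)

\bibitem{ch16} Corwin, I., Hammond, A.: KPZ line ensemble. Probab. Theory Relat. Fields {\bf 166}, 67--185 (2016)

\bibitem{cosz} Corwin, I., O'Connell, N., Sepp\"al\"ainen, T., Zygouras, N.: Tropical combinatorics and Whittaker functions. Duke Math. J. {\bf 163}, 513--563 (2014)

\bibitem{dm} Dimitrov, E., Matetski, K.: Characterization of Brownian Gibbsian line ensembles. Ann. Probab. {\bf 49}, 2477--2529 (2021)

\bibitem{dw} Dimitrov, E., Wu, X.: Tightness of $(H,H^{RW})$-Gibbsian line ensembles. arXiv:2108.07484

\bibitem{ggs} Gomez, R., Gourevitch, D., Sahi, S.: Generalized and degenerate Whittaker models. Compos. Math. {\bf 153}, 223--256 (2017)

\bibitem{kl} Krajenbrink, A., Le Doussal, P.: Integrable matrix probabilistic diffusions and the matrix stochastic heat equation. arXiv:2410.01764

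\bibitem{ls} Landon, B., Sosoe, P.: Tail bounds for the O'Connell--Yor polymer. Electron. J. Probab. {\bf 29} (2024)

\bibitem{noc12} O'Connell, N.: Directed polymers and the quantum Toda lattice. Ann. Probab. {\bf 40}, 437--458 (2012)

\bibitem{noc21} O'Connell, N.: Interacting diffusions on positive definite matrices. Probab. Theory Relat. Fields {\bf 180}, 679--726 (2021)

\bibitem{osz} O'Connell, N., Sepp\"al\"ainen, T., Zygouras, N.: Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. Invent. Math. {\bf 197}, 361--416 (2014)

\bibitem{oy} O'Connell, N., Yor, M.: Brownian analogues of Burke's theorem. Stoch. Process. Appl. {\bf 96}, 285--304 (2001)

\bibitem{sw} Saumard, A., Wellner, J.A.: Log-concavity and strong log-concavity: a review. Stat. Surv. {\bf 8}, 45--114 (2014)

\bibitem{sv} Stroock, D.W., Varadhan, S.R.S.: Multidimensional Diffusion Processes. Springer, 1979.

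\bibitem{virag} Vir\'ag, B.: The heat and the landscape I. arXiv:2008.07241

\bibitem{wu} Wu, X.: Applications of optimal transport to Dyson Brownian motions and beyond. Preprint (2023)

\end{thebibliography}
\end{document}
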